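\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\S{\mathbb S}
\def\eps{\varepsilon}
\def\C{{\rm C}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sgn}{sgn}

\title{Hopf rigidity and conformal boundary rigidity below $\C^{1,1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Riemannian metrics of class $\C^s$, $0<s<2$, whose shortest curves are uniquely determined by their endpoints. We prove that, if $s>2-\frac 2{n-1}$, then an $n$-torus whose universal cover has this property is flat, and a metric with this property on a bounded domain is determined in its conformal class by the boundary distances. This extends the theorems of Hopf, Burago--Ivanov and Mukhometov--Romanov below $\C^{1,1}$ in every dimension, and to all H\"older metrics on surfaces.
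\end{abstract}

\maketitle

\section{Introduction}

Metrics without conjugate points are the subject of some of the best known rigidity theorems of Riemannian geometry. The setting is the following. Let $n\geq 2$, and let $X$ be either $\R^n$ with a $\Z^n$-periodic metric $g$, that is, the universal cover of a torus $(\T^n,g)$, or the closure of a bounded smooth domain $\Omega\subseteq\R^n$ with a metric $g$. The distance between two points is
\[
d(x,y):=\inf\bigg\{\int_0^1\sqrt{g_{\gamma}\dot\gamma\cdot\dot\gamma}\,dt:\ \gamma\in{\rm Lip}([0,1];X),\ \gamma(0)=x,\ \gamma(1)=y\bigg\}\,,
\]
and we say that $g$ is \emph{uniquely geodesic} if any two points of $X$ are joined by exactly one shortest curve. For a smooth periodic metric this is equivalent to the absence of conjugate points. On a domain it is true for every \emph{simple} metric, that is, a smooth metric for which $\partial\Omega$ is strictly convex and all the exponential maps are diffeomorphisms onto $\overline\Omega$.

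Two classical results concern these metrics. The first was proved by E.~Hopf~\cite{Hopf} for $n=2$, while the general case, long known as the Hopf conjecture, is due to Burago and Ivanov.

\begin{theorem}[\cite{Hopf,BI}]\label{oldhopf}
A smooth Riemannian torus without conjugate points is flat.
\end{theorem}

The second solves the inverse kinematic problem of seismology, in which an isotropic wave speed has to be recovered from the travel times between boundary points.

\begin{theorem}[\cite{Muk,MR}, see also \cite{Cro}]\label{oldmuk}
If two simple metrics $g$ and $f^2g$ on $\overline\Omega$ give the same distance to each pair of points of $\partial\Omega$, then they coincide.
\end{theorem}

With ``uniquely geodesic'' as the hypothesis, neither statement involves any derivative of $g$, so it is natural to ask whether the two theorems survive for rough metrics. The question matters in particular for the second one, since real wave speeds are not smooth. For the linearized problem, namely the injectivity of the geodesic X-ray transform, it was raised by Ilmavirta and Kykk\"anen~\cite{IK}, who reached the class $\C^{1,1}$ (see also~\cite{KMS}). They regard this class as the natural limit on the H\"older scale, because the geodesic flow is lost below it. As far as we know, neither Theorem~\ref{oldhopf} nor Theorem~\ref{oldmuk} was known in any H\"older class below $\C^{1,1}$.

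Let us explain the difficulty. The classical proofs average over all geodesics, using that the geodesic flow preserves the Liouville measure. For a $\C^{1,\alpha}$ metric with $\alpha<1$, the geodesic equation may have several solutions with the same initial data, and a solution may fail to be minimizing on every interval~\cite{Har,HW,SS}. For a $\C^{0,\alpha}$ metric there is no equation at all. The theory of~\cite{DL,Amb} requires Sobolev or $BV$ Christoffel symbols, and the constructions of the flow on singular spaces in~\cite{KLP,BMS} require a lower curvature bound. Shortest curves, on the other hand, always exist, and Lytchak and Yaman~\cite{LY} showed that they are $\C^{1,\frac\alpha{2-\alpha}}$ for a $\C^{0,\alpha}$ metric. We will build the flow out of these curves.

For $0<s<2$, we write $\C^s$ for $\C^{0,s}$ if $s\leq 1$, and for $\C^{1,s-1}$ if $s>1$. Our main result reads as follows.

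\begin{mainthm}[Hopf rigidity]\label{A}
Let $g$ be a $\Z^n$-periodic, uniquely geodesic metric of class $\C^s$ on $\R^n$, with $s>2-\frac2{n-1}$. Then $(\T^n,g)$ is isometric to a flat torus, through a $\C^1$ diffeomorphism.
\end{mainthm}

Thus every H\"older metric is allowed for $n=2$, every $\C^{1,\alpha}$ metric with $\alpha>0$ for $n=3$, and every $\C^{1,\alpha}$ metric with $\alpha>\frac{n-3}{n-1}$ for $n\geq 4$. No curvature bound is assumed, and $g$ is not supposed to be a limit of smooth metrics without conjugate points. On a domain, the exponent can be lowered if the roughness stays away from the boundary.

\begin{definition}\label{adm}
A uniquely geodesic metric $g$ of class $\C^s$ on $X$ is \emph{admissible} in each of the following two cases:
\begin{itemize}
\item[(I)] $s>2-\frac 2{n-1}$;
\item[(II)] $s>2-\frac 4n$, $X=\overline\Omega$ is bounded, $g$ is smooth in a neighborhood of $\partial\Omega$ in $X$, and $\partial\Omega$ has positive definite second fundamental form.
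\end{itemize}
\end{definition}

\begin{mainthm}[Conformal boundary rigidity]\label{B}
If two admissible metrics $g$ and $f^2g$ on a bounded domain $\overline\Omega$ give the same distance to each pair of points of $\partial\Omega$, then they coincide.
\end{mainthm}

In dimension three, case~(II) includes wave speeds which in the interior are merely Lipschitz, or $\C^{0,\alpha}$ with $\alpha>2/3$. There are admissible metrics of exactly the stated regularity. For instance, $dr^2+(r+r^{1+s})^2g_{\S^{n-1}}$ on the unit ball is $\C^s$ and no better in Cartesian coordinates, and it is uniquely geodesic because it is ${\rm CAT}(0)$, being a uniform limit of convex balls in Cartan--Hadamard manifolds.

Both results come from a version of Liouville's theorem. Let $\Omega$ denote the interior of $X$ in all cases, and let $\mu$ be the Liouville measure on the unit tangent bundle $S\Omega$. We call \emph{line} a curve $\gamma:I\to\Omega$ on an open interval $I\ni 0$ such that $d(\gamma(t),\gamma(t'))=|t-t'|$, and which tends to $\partial\Omega$ at each finite end of $I$.

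\begin{mainthm}[Liouville's theorem]\label{C}
Let $g$ be admissible. Then for $\mu$-a.e.\ $z\in S\Omega$ there is exactly one line $\gamma_z:I_z\to\Omega$ with $(\gamma_z(0),\dot\gamma_z(0))=z$. For every $t\in\R$, the map $\phi_t(z):=(\gamma_z(t),\dot\gamma_z(t))$ is, up to null sets, a $\mu$-preserving bijection from $\{z:t\in I_z\}$ onto $\{z:-t\in I_z\}$.
\end{mainthm}

The idea of the proof is to label the directions at $x$ by the point $a$ at which they hit a fixed hypersurface. The flux at $x$ of the directions with label in a given set is then the vector area of the surface $a\mapsto-\nabla_xd(x,a)$. This is a limit of superpositions of cross products of gradients, so it has zero divergence, and no derivative of $g$ is involved.

Two remarks are in order. The first concerns what is borrowed. Once Theorem~\ref{C} is available, we follow the argument of Burago and Ivanov~\cite{BI} for Theorem~\ref{A}, and the one of Croke~\cite{Cro} for Theorem~\ref{B}. In Lemma~\ref{first}, the error caused by the roughness of $g$ is measured by the displacement of the competitor rather than by the length of the arc, and the resulting estimates are summed over a geometric sequence of scales. This is the technique used by Cinti and Pratelli~\cite{CP} for planar isoperimetric sets with density, and the regularity of shortest curves which it yields is that of~\cite{LY}. Closed forms built from differentials of distance functions appear in Ivanov's work on fillings~\cite{Iv}. The sources of the other tools are indicated where they are used.

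The second remark concerns what is left open. For $n\geq 3$ we do not reach all H\"older exponents, and we do not know whether the thresholds in Definition~\ref{adm} are sharp. They are used only to make $a\mapsto\nabla_xd(x,a)$ H\"older with an exponent larger than $\frac{n-2}{n-1}$, which is what Lemma~\ref{jac} requires.

\subsection{Notation}
We set $m=n-1$. The metric at $x$ is a positive symmetric matrix $g_x$, the symbols $v\cdot w$ and $|v|$ are Euclidean, and $|v|_x=\sqrt{g_xv\cdot v}$. We fix $M$ such that $M^{-1}|v|\leq|v|_x\leq M|v|$. Balls $B_r(x)$, gradients and divergences are Euclidean. We write $S_x=\{u:|u|_x=1\}$, we denote by $du$ the round measure on $S_x$ given by $g_x$, and for $U\subseteq\Omega$ we let $SU=\{(x,u):x\in U,\,u\in S_x\}$. Then $d\mu=du\,d\vol_g$, with $d\vol_g=\sqrt{\det g_x}\,dx$. Boundaries of open sets, including $S_x$, carry the usual orientation.

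A \emph{segment} is a shortest curve on a compact interval, parametrized so that $|\dot\gamma|_\gamma=1$ a.e., and $xy$ is the segment from $x$ to $y$. By uniqueness and the Ascoli--Arzel\`a Theorem, $xy$ depends continuously on $x$ and $y$. The \emph{state} of a $\C^1$ curve $\gamma$ at time $t$ is the pair $(\gamma(t),\dot\gamma(t))$. Constants $C$ may depend on $g$ and on the compact sets under consideration, and may change at each occurrence.

\section{Proof of the main results}

Throughout this section, $g$ is an admissible metric of class $\C^s$, with $0<s<2$. We first study the regularity of $d$, then we prove a local form of Theorem~\ref{C}, and finally we deduce the three theorems. We start with a substitute for the first variation formula.

\begin{lemma}\label{first}
For every compact set $K\subseteq\Omega$ there are $C,\,\bar\ell>0$ such that each segment $\gamma:[0,\ell]\to K$ with $\ell\leq\bar\ell$ is of class $\C^1$, with
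\begin{equation}\label{holder}
|\dot\gamma(t)-\dot\gamma(t')|\leq C|t-t'|^{s/2}\,.
\end{equation}
Moreover, setting $\xi=g_\gamma\dot\gamma$, for every $h\in\R^n$ with $|h|^{1-s/2}=\ell$ one has
\begin{equation}\label{endpoint}
d\big(\gamma(0),\gamma(\ell)+h\big)\leq\ell+\xi(\ell)\cdot h+C|h|^{1+s/2}\,.
\end{equation}
\end{lemma}
\begin{proof}
Let $x\in K$, $v\in S_x$, $|w|\leq1$, and let $h$ be small. Using $\sqrt q\leq(1+q)/2$ and expanding $g_{x+h}$, we get
\begin{equation}\label{taylor}
|v+w|_{x+h}\leq 1+g_xv\cdot w+\eta(x,v)\cdot h+C\big(|w|^2+|h|^s\big)\,,
\end{equation}
where $\eta=0$ if $s\leq1$, and $\eta_i(x,v)=\frac12\,\partial_ig_xv\cdot v$ if $s>1$. In both cases $\eta$ is bounded. For a Lipschitz map $\varphi:[0,\ell]\to\R^n$, put
\[
J(\varphi):=\int_0^\ell \xi\cdot\dot\varphi+\eta(\gamma,\dot\gamma)\cdot\varphi\ dt\,.
\]
Let $\beta=\frac s{2-s}$ and $\lambda=\ell^\beta$, so that $(\lambda\ell)^s=\lambda^2$. If $\varphi(0)=0$ and $|\dot\varphi|\leq1$, the competitor $\gamma+\lambda\varphi$ stays within $\lambda\ell$ of $\gamma$. Hence it lies in $\Omega$ if $\bar\ell$ is small, and~(\ref{taylor}) gives
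\begin{equation}\label{comp}
d\big(\gamma(0),\gamma(\ell)+\lambda\varphi(\ell)\big)\leq\ell+\lambda J(\varphi)+C\ell\lambda^2\,.
\end{equation}
If also $\varphi(\ell)=0$, the left hand side equals $\ell$. Using both $\varphi$ and $-\varphi$, we find
\begin{equation}\label{stat}
|J(\varphi)|\leq C\ell^{1+\beta}\qquad\hbox{whenever $\varphi(0)=\varphi(\ell)=0$ and $|\dot\varphi|\leq1$}\,.
\end{equation}
Denote averages on $[0,\ell]$ by a bar, let $e(t)$ be a measurable unit vector with $(\xi-\bar\xi)\cdot e=|\xi-\bar\xi|$, and take $\dot\varphi=(e-\bar e)/2$. Then~(\ref{stat}) yields
\[
\frac1\ell\int_0^\ell|\xi-\bar\xi|\,dt\leq C(\ell^\beta+\ell)\leq C\ell^{s/2}\,.
\]
The same holds on every subinterval, so $\xi$ is $\frac s2$-H\"older by Campanato's criterion. Since $\dot\gamma=g_\gamma^{-1}\xi$, this proves~(\ref{holder}).

The vector $h$ in~(\ref{endpoint}) has the form $h=\lambda\ell e$ with $|e|=1$. Let $\ell_j=2^{-j}\ell$, and let $\varphi_j$ vanish on $[0,\ell-\ell_j]$ and then grow linearly up to $\varphi_j(\ell)=e$. The map $\ell_j(\varphi_j-\varphi_{j+1})$ can be used in~(\ref{stat}) for the restriction of $\gamma$ to $[\ell-\ell_j,\ell]$, so that
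\[
|J(\varphi_j)-J(\varphi_{j+1})|\leq C\ell_j^\beta\,.
\]
As $J(\varphi_j)\to\xi(\ell)\cdot e$, summing over $j$ gives $|J(\varphi_0)-\xi(\ell)\cdot e|\leq C\lambda$. We conclude by applying~(\ref{comp}) to $\ell\varphi_0$, because $\ell\lambda^2=|h|^{1+s/2}$.
\end{proof}

To get a matching lower bound we have to prolong segments. The argument is the usual one for ${\rm CAT}(0)$ manifolds, see~\cite[Proposition~II.5.12]{BH}.

\begin{lemma}\label{ext}
A segment $yx$ with $y\neq x\in\Omega$ can be prolonged beyond $x$, as a segment, by any given length or else until it reaches $\partial\Omega$. Every segment contained in $\Omega$ is part of a line.
\end{lemma}
\begin{proof}
If no prolongation existed, then $x\notin yw$ for every $w\neq x$. Moving along the segments $yw$ we would contract a small sphere around $x$ to the point $y$ inside $\R^n\setminus\{x\}$, which is impossible. So a prolongation exists, and for the same reason a maximal one cannot stop at a point of $\Omega$. To obtain a line, prolong the two ends alternately, each time by length $1$ or until $\partial\Omega$ is reached.
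\end{proof}

For distinct $x,\,y\in\Omega$, let $u_x(y)\in S_x$ be the initial velocity of $xy$. The map $u_x$ is constant along each segment of $\Omega$ issuing from $x$, and by~(\ref{holder})
\begin{equation}\label{radial}
u_x(y)-\frac{y-x}{|y-x|_x}\longrightarrow 0\qquad\hbox{as $y\to x$}\,.
\end{equation}

\begin{lemma}\label{dist}
The function $d$ is of class $\C^1$ on $\Omega\times\Omega$ outside the diagonal, and $\nabla_xd(x,y)=-g_xu_x(y)$. If $K,\,K'\subseteq\Omega$ are disjoint compact sets, then
\begin{equation}\label{theta}
|u_x(y)-u_x(y')|\leq C|y-y'|^\theta\qquad\forall\,x\in K,\ y,\,y'\in K'\,,
\end{equation}
with $\theta=\frac s2$. If $g$ is smooth near $K'$, one can take $\theta=\frac{2s}{s+2}$.
\end{lemma}
\begin{proof}
Let $\kappa=1+s/2$ in general, and $\kappa=2$ if $g$ is smooth near $K'$. Let $x\in K$ and $y\in K'$, and call $\xi_0,\,\xi_1$ the values of $g_\gamma\dot\gamma$ at the two ends of $\gamma=xy$. We claim that, for small $h$ and $k$,
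\begin{equation}\label{two}
\big|d(x+h,y+k)-d(x,y)+\xi_0\cdot h-\xi_1\cdot k\big|\leq C\big(|h|^{1+s/2}+|k|^\kappa\big)\,.
\end{equation}
The upper bound for $d(x+h,y+k)$ follows by applying~(\ref{endpoint}) to a final piece of $\gamma$ and to a reversed initial piece. In the smooth case, we use instead the classical first variation formula on a final piece of fixed length, which has error $C|k|^2$. For the lower bound, prolong $\gamma$ at both ends by a fixed small length to a segment $x^-y^+$. This is $\C^1$ near $x$ and $y$, so the same upper bounds give
\begin{align*}
d(x^-,x+h)&\leq d(x^-,x)+\xi_0\cdot h+C|h|^{1+s/2}\,,\\
d(y+k,y^+)&\leq d(y,y^+)-\xi_1\cdot k+C|k|^\kappa\,.
\end{align*}
Inserting them in
\[
d(x+h,y+k)\geq d(x^-,y^+)-d(x^-,x+h)-d(y+k,y^+)\,,
\]
we complete the proof of~(\ref{two}). Since the estimate is locally uniform, $d$ is $\C^1$, and $\nabla_xd=-\xi_0$.

Let now $y'=y+k\in K'$. We use~(\ref{two}) at $(x,y)$ with the increments $(h,k)$ and $(0,k)$, and at $(x,y')$ with the increment $(h,0)$, obtaining
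\[
\big|\big(\nabla_xd(x,y')-\nabla_xd(x,y)\big)\cdot h\big|\leq C\big(|h|^{1+s/2}+|k|^\kappa\big)\,.
\]
The choice $|h|^{1+s/2}=|k|^\kappa$ gives~(\ref{theta}) with $\theta=\frac{\kappa s}{s+2}$.
\end{proof}

We can now choose the hypersurface which labels the directions near a given point.

\begin{lemma}\label{screen}
For every $x_0\in\Omega$ there are an open set $D\subset\subset\Omega$ with $\C^1$ boundary $\Sigma$, and a ball $B=B_r(x_0)\subset\subset D$, such that
\begin{itemize}
\item[(i)] a segment issuing from a point of $B$ lies outside $\overline D$ at all times after its first intersection with $\Sigma$;
\item[(ii)] estimate~(\ref{theta}) holds for $K=\overline B$ and $K'=\Sigma$, with some $\frac{m-1}m<\theta<1$.
\end{itemize}
\end{lemma}
\begin{proof}
In case~(I), let $D=\{d(x_0,\cdot)<R\}$ with $R$ small. By Lemma~\ref{dist}, its boundary $\Sigma=\{d(x_0,\cdot)=R\}$ is a compact $\C^1$ hypersurface. For $a\in\Sigma$, the final velocity $-u_a(x)$ of $xa$ points strictly out of $D$ when $x=x_0$, hence by continuity for all $x$ in a small ball $B$. So a segment issuing from $B$ can meet $\Sigma$ only by crossing it outwards, which gives~(i). Moreover, $\frac s2>\frac{m-1}m$ is exactly the inequality in~(I).

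In case~(II), let $\rho=d(\cdot,\partial\Omega)$ and $D=\{\rho>\delta\}$. We take $\delta<\rho(x_0)$ so small that $g$ and $\rho$ are smooth on $\{\rho\leq2\delta\}$ and the level sets of $\rho$ there are strictly convex. Let $B\subset\subset D$ be any ball centered at $x_0$. Along a geodesic in this collar, $\dot\rho=0$ implies $\ddot\rho<0$. Hence a segment coming from $D$ meets $\Sigma$ with $\dot\rho<0$, and $\rho$ keeps decreasing. If it reaches $\partial\Omega$ it ends there, since a shortest curve has no interior point on a strictly convex boundary. This gives~(i). Finally, $g$ is smooth near $\Sigma$, and $\frac{2s}{s+2}>\frac{m-1}m$ is exactly the inequality in~(II).
\end{proof}

The sets $D$, $\Sigma$ and $B$ remain fixed up to the end of Lemma~\ref{local}. Since segments may branch, or be tangent to each other, the map $u_x:\Sigma\to S_x$ need not be injective. The next lemma replaces injectivity; Alexander duality is used in a similar way for ${\rm CAT}(0)$ manifolds in~\cite{Th}.

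\begin{lemma}\label{fibres}
For every $x\in B$, the map $u_x:\Sigma\to S_x$ has degree $1$, and the preimage of each point is nonempty and connected.
\end{lemma}
\begin{proof}
For $y\in\overline D$ and $0\leq t\leq1$, let $c_t(y)$ be the point of $xy$ at distance $t\,d(x,y)$ from $x$. By Lemma~\ref{screen}(i), $c_t$ maps $D$ into $D$ and $\overline D$ into $\overline D$; in particular $D$ is contractible. By~(\ref{radial}), the maps
\[
a\longmapsto\frac{c_t(a)-x}{|c_t(a)-x|_x}
\]
converge to $u_x$ uniformly on $\Sigma$ as $t\to0$. For $t=1$ we have the radial projection of $\partial D$ from a point of $D$, whose degree is $1$. So $u_x$ has degree $1$, and it is onto.

Fix $u\in S_x$ and let
\[
\Gamma:=\{x\}\cup\big\{y\in\overline D\setminus\{x\}:\ u_x(y)=u\big\}\,.
\]
This set is compact, and it is connected because it is a union of segments issuing from $x$. We claim that $D\setminus\Gamma$ has trivial reduced homology. Let $Y\subseteq D\setminus\Gamma$ be compact, so that $|u_x-u|_x\geq2\delta$ on $Y$ for some $0<\delta<1$. If $\rho$ is small, then by~(\ref{radial}) the contractible set
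\[
W:=\bigg\{y:\ 0<|y-x|_x<\rho,\ \ \Big|\frac{y-x}{|y-x|_x}-u\Big|_x>\delta\bigg\}
\]
lies in $D\setminus\Gamma$, and contains $c_t(Y)$ for small $t>0$. Since $c_t(Y)\subseteq D\setminus\Gamma$ for all $0<t\leq1$, the set $Y$ can be contracted within $D\setminus\Gamma$, and the claim follows.

Let $F=\S^n\setminus D$, where $\S^n=\R^n\cup\{\infty\}$. The complements of $F$ and of $F\cup\Gamma$ are $D$ and $D\setminus\Gamma$. By Alexander duality, both $F$ and $F\cup\Gamma$ have then trivial reduced \v Cech cohomology $\widetilde H^*$. The Mayer--Vietoris sequence
\[
\widetilde H^0(F)\oplus\widetilde H^0(\Gamma)\longrightarrow\widetilde H^0(F\cap\Gamma)\longrightarrow\widetilde H^1(F\cup\Gamma)
\]
shows that $F\cap\Gamma$ is connected, and this set is the preimage of $u$ in $\Sigma$.
\end{proof}

We also need a fact about the degree of H\"older maps. It is known, see~\cite{Zu,Olb}, but the proof is short.

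\begin{lemma}\label{jac}
Let $Q\subseteq\R^m$ be a closed cube, and let $\psi$ be a $\theta$-H\"older map from a neighborhood of $Q$ to $\R^m$, with $\frac{m-1}m<\theta<1$. Then $\psi(\partial Q)$ is negligible, $\deg(\psi,Q,\cdot)$ is integrable, and the standard mollifications $\psi_\eps$ satisfy, for small $\eps$,
\[
\bigg|\int_Q\det D\psi_\eps\,dq-\int_{\R^m}\deg(\psi,Q,y)\,dy\bigg|\leq C\eps^{m\theta-m+1}\,,
\]
where $C$ depends only on $Q$, on $\theta$ and on the H\"older constant of $\psi$.
\end{lemma}
\begin{proof}
The set $\psi(\partial Q)$ is covered by $C\eps^{1-m}$ balls of radius $C\eps^\theta$, so its $m$-dimensional Hausdorff measure is zero. All the first derivatives of $H(\tau,q):=\psi_\tau(q)$ are bounded by $C\tau^{\theta-1}$. For $\eps'<\eps$ and almost every $y$, the degrees of $\psi_\eps$ and $\psi_{\eps'}$ at $y$ differ at most by the number of solutions of $H=y$ in $[\eps',\eps]\times\partial Q$. The area formula then gives
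\[
\int_{\R^m}\big|\deg(\psi_\eps,Q,y)-\deg(\psi_{\eps'},Q,y)\big|\,dy\leq C\int_0^\eps\tau^{m(\theta-1)}\,d\tau\leq C\eps^{m\theta-m+1}\,.
\]
As $\eps'\to0$, the degree of $\psi_{\eps'}$ converges to that of $\psi$ outside $\psi(\partial Q)$. We conclude by Fatou's Lemma, since the integral of $\deg(\psi_\eps,Q,\cdot)$ equals $\int_Q\det D\psi_\eps$.
\end{proof}

The following lemma is the core of the paper.

\begin{lemma}\label{flux}
There is a $\mu$-negligible Borel set $N\subseteq SB$ such that, for each $z=(x,u)\in SB\setminus N$, exactly one point $a=a(z)\in\Sigma$ satisfies $u_x(a)=u$. For every Borel set $A\subseteq\Sigma$ and every $\chi\in\C^1_c(B)$, one has
\begin{equation}\label{divfree}
\int_{\{a(z)\in A\}}\nabla\chi(x)\cdot u\ d\mu(x,u)=0\,.
\end{equation}
\end{lemma}
\begin{proof}
Call \emph{cell} a set $A=\sigma(Q)$, where $\sigma$ is an orientation preserving local $\C^1$ parametrization of $\Sigma$ and $Q$ is a closed cube in its domain, and write $\partial A=\sigma(\partial Q)$. By Lemma~\ref{screen}(ii) and the covering argument in Lemma~\ref{jac}, the set $u_x(\partial A)$ is negligible in $S_x$ for every $x\in B$. Choose countably many cells $A_j$ whose interiors form a base of the topology of $\Sigma$, and let
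\[
N:=\Big\{(x,u_x(a)):\ x\in B,\ a\in\bigcup\nolimits_j\partial A_j\Big\}\,.
\]
This set is $\sigma$-compact, and negligible by Fubini's Theorem. If $(x,u)\notin N$, the preimage of $u$ is nonempty, connected and disjoint from all the $\partial A_j$, hence it is a single point $a(x,u)$. The map $a$ has closed graph and $\Sigma$ is compact, so $a$ is continuous on $SB\setminus N$.

Let now $A=\sigma(Q)$ be any cell. Since $u_x$ has degree $1$ on $\Sigma$, the additivity of the degree gives
\begin{equation}\label{zeroone}
\deg(u_x,A,u)={\bf 1}_A\big(a(x,u)\big)\qquad\hbox{for every $x\in B$ and a.e.\ $u\in S_x$}\,.
\end{equation}
The validity of~(\ref{divfree}) for $A$ means that the vector field
\[
V(x):=\sqrt{\det g_x}\int_{S_x}{\bf 1}_A\big(a(x,u)\big)\,u\,du
\]
has zero distributional divergence in $B$. To compute $V$, fix $x\in B$ and a Euclidean unit vector $e$. Let $\pi$ be the orthogonal projection on $e^\perp$, and orient $e^\perp$ by the form $\det(e,\cdot,\dots,\cdot)$. If $(u,w_1,\dots,w_m)$ is a positive $g_x$-orthonormal basis, the signed Jacobian of $\pi g_x:S_x\to e^\perp$ at $u$ is
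\[
\det(e,g_xw_1,\dots,g_xw_m)=\det g_x\,\det(g_x^{-1}e,w_1,\dots,w_m)=\sqrt{\det g_x}\ e\cdot u\,.
\]
Let $\psi(q)=\pi g_xu_x(\sigma(q))$. By the area formula, by~(\ref{zeroone}) and by the formula for the degree of a composition,
\begin{equation}\label{area}
e\cdot V(x)=\int_{e^\perp}\ \sum_{u\in S_x:\ \pi g_xu=y}\sgn(e\cdot u)\deg(u_x,A,u)\,dy=\int_{e^\perp}\deg(\psi,Q,y)\,dy\,.
\end{equation}
Let $\zeta_\eps(x,q)$ be the mollification of $-d(x,\sigma(q))$ in the variable $q$ only. By Lemma~\ref{dist} we have $\psi_\eps=\pi\nabla_x\zeta_\eps(x,\cdot)$. Define
\[
V_\eps(x):=\int_Q\nabla_x\partial_{q_1}\zeta_\eps\times\cdots\times\nabla_x\partial_{q_m}\zeta_\eps\ dq\,,
\]
where the cross product is given by $v\cdot(w_1\times\cdots\times w_m)=\det(v,w_1,\dots,w_m)$. Then $e\cdot V_\eps(x)=\int_Q\det D\psi_\eps$. The H\"older constant of $\psi$ is bounded independently of $x$ and $e$, so~(\ref{area}) and Lemma~\ref{jac} show that $V_\eps\to V$ uniformly in $B$.

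For fixed $q$, the functions $\partial_{q_i}\zeta_\eps(\cdot,q)$ are $\C^1$ in $B$. The cross product of the gradients of $n-1$ smooth functions has zero divergence, and by approximation the same holds, in the sense of distributions, for $\C^1$ functions. Hence $\Div V_\eps=0$, and then $\Div V=0$.

Finally, for fixed $\chi$ the left hand side of~(\ref{divfree}) is a finite signed measure in $A$. It vanishes on cells, and also on all Borel subsets of their boundaries, because the sets $u_x(\partial A)$ are negligible. By a decomposition in dyadic cubes it vanishes on every open subset of a chart, hence identically.
\end{proof}

We now turn this infinitesimal identity into an invariance property. For $E\subseteq S\Omega$ and $t>0$, we denote by $P_t(E)$ the set of the initial states of all the segments $\gamma:[0,t]\to\Omega$ whose final state belongs to $E$. The regularization in the next proof is the one used for the superposition principle, see~\cite[Section~8.2]{AGS}.

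\begin{lemma}\label{local}
If $E\subseteq SB_{r/4}(x_0)$ is a Borel set and $0<t\leq\frac r{4M}$, then $\mu(P_t(E))=\mu(E)$.
\end{lemma}
\begin{proof}
All the balls below are centered at $x_0$. Let $\nu$ be the image on $B\times\Sigma$ of the restriction of $\mu$ to $SB$, under the map $(x,u)\mapsto(x,a(x,u))$. Disintegrate $\nu$ with respect to the variable $a$ into probability measures $\nu_a$ on $B$. Using~(\ref{divfree}) for a countable dense family of functions $\chi$, we find that for almost every $a$, with respect to the second marginal of $\nu$,
\[
\Div(v\,\nu_a)=0\quad\hbox{in $B$}\,,\qquad\hbox{where } v(x):=u_x(a)\,.
\]
Fix such a point $a$. The field $v$ is continuous on $\overline B$, and $|v|\leq M$. For $x\in\overline{B_{r/2}}$, let $T_a(x)$ be the point of $xa$ at distance $t$ from $x$. An integral curve of $v$ has unit speed, and $d(\cdot,a)$ decreases along it at unit rate by Lemma~\ref{dist}. By the uniqueness of segments, the only integral curve issuing from $x$ is then $xa$. The Ascoli--Arzel\`a Theorem therefore gives, for every $\delta>0$, some $\delta'>0$ such that every $M$-Lipschitz curve $c$ starting in $B_{r/2}$ satisfies
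\begin{equation}\label{stable}
\int_0^t|\dot c-v(c)|\,d\tau<\delta'\qquad\Longrightarrow\qquad|c(t)-T_a(c(0))|<\delta\,.
\end{equation}

Let $\rho_\eps$ be a standard mollifier, with $\eps<r/4$, and define on $B_{3r/4}$
\begin{align*}
\nu^\eps:=\nu_a*\rho_\eps+\eps\,,&&v^\eps:=\frac{(v\,\nu_a)*\rho_\eps}{\nu^\eps}\,.
\end{align*}
The field $v^\eps$ is smooth, $|v^\eps|\leq M$, and $\Div(v^\eps\nu^\eps)=0$, so its flow $T^\eps_\tau$ preserves $\nu^\eps\,dx$. Within time $t$, a trajectory starting in $B_{r/2}$ stays in $B_{3r/4}$, and a trajectory ending in $B_{r/4}$ starts in $B_{r/2}$. By the uniform continuity of $v$,
\[
\int_{B_{r/2}}\int_0^t|v^\eps-v|(T^\eps_\tau x)\,d\tau\ \nu^\eps(x)\,dx\leq t\int_{B_{3r/4}}|v^\eps-v|\,\nu^\eps\,dx\longrightarrow0\,.
\]
Together with~(\ref{stable}), this implies that for every $G\in\C_c(B_{r/4})$
\[
\int G\,\nu^\eps\,dx=\int_{B_{r/2}}G\circ T^\eps_t\ \nu^\eps\,dx=\int_{B_{r/2}}G\circ T_a\ \nu^\eps\,dx+o(1)\,.
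\]
The function $G\circ T_a$ is continuous and compactly supported in $B_{r/2}$, so in the limit $\int G\,d\nu_a=\int_{B_{r/2}}G\circ T_a\,d\nu_a$. In other words, the image of $\nu_a$ under $T_a$ coincides with $\nu_a$ on $B_{r/4}$.

Let $E'=\{(x,a):(x,u_x(a))\in E\}$. Integrating in $a$, we obtain
\[
\mu(E)=\nu(E')=\nu\big(\{(x,a)\in B_{r/2}\times\Sigma:\ (T_a(x),a)\in E'\}\big)\,.
\]
The last term is the $\mu$-measure of the set of those $z=(x,u)\in SB_{r/2}\setminus N$ for which the segment from $x$ to $a(z)$ has its state at time $t$ in $E$. This set is $P_t(E)\setminus N$. Indeed $P_t(E)\subseteq SB_{r/2}$, and a segment of length $t$ with initial state $z\in SB_{r/2}\setminus N$ can be prolonged up to $\Sigma$, which it must meet at $a(z)$.
\end{proof}

The three theorems can now be deduced, starting from the last one.

\begin{proof}[Proof (of Theorem~\ref{C})]
Cover $\Omega$ with countably many balls $B_{r/4}(x_0)$ as above, and call now $N$ the union of the corresponding negligible sets. We regard $\mu$ as an outer measure, and we claim that
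\begin{equation}\label{ineq}
\mu(P_t(E))\leq\mu(E)\qquad\forall\,E\subseteq S\Omega,\ t>0\,.
\end{equation}
Given a compact set $K\subseteq\Omega$, define $P_t^K$ as $P_t$, using only segments contained in $K$. Finitely many of our balls cover $K$. Splitting a Borel hull of $E\cap SK$ accordingly, Lemma~\ref{local} gives $\mu(P^K_t(E))\leq\mu(E)$ for all $E$ and all $t$ below a threshold depending only on $K$. The restriction on $t$ can be removed because $P^K_{t+t'}(E)\subseteq P^K_t(P^K_{t'}(E))$. Letting $K$ increase to $\Omega$, we get~(\ref{ineq}).

By Lemmas~\ref{fibres} and~\ref{ext}, every $z\in S\Omega$ is the state at time $0$ of some line. Suppose that two lines with state $z$ at time $0$ do not coincide for positive times, and let $t_0\geq0$ be the last time up to which they agree. By the definition of line, $t_0$ is interior to both domains, so their common position at $t_0$ lies in one of our balls. Take a rational $t\in[0,t_0]$ so close to $t_0$ that the lines stay in this ball on $[t,t_0]$. At time $t$ they have the same state, but they separate before reaching the corresponding hypersurface $\Sigma$. By the uniqueness of segments they meet $\Sigma$ at different points, so their state at time $t$ belongs to $N$. Therefore $z$ lies in $N$ or in $P_t(N)$ for some rational $t>0$, and these sets are negligible by~(\ref{ineq}). Negative times are handled with the map $(x,u)\mapsto(x,-u)$, which preserves $\mu$. Hence $\gamma_z$ is unique for all $z$ in a Borel set $Z$ of full measure.

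The map $(t,z)\mapsto\phi_t(z)$ is Borel for $z\in Z$, since the triples formed by the length, the initial state and the final state of a segment in $\Omega$ make up a $\sigma$-compact set. By~(\ref{ineq}) and its analogue for negative times,
\begin{equation}\label{ineq2}
\mu(\phi_t^{-1}(E))\leq\mu(E)\qquad\forall\,E\subseteq S\Omega,\ t\in\R\,.
\end{equation}
In particular, $Z_t:=\{z\in Z:\ t\in I_z,\ \phi_t(z)\in Z\}$ differs from $\{z:t\in I_z\}$ by a null set. For $z\in Z_t$, uniqueness gives $\gamma_{\phi_t(z)}=\gamma_z(t+\cdot)$, so $\phi_t:Z_t\to Z_{-t}$ is a bijection with inverse $\phi_{-t}$. Applying~(\ref{ineq2}) to both maps, we conclude that they preserve $\mu$.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{B})]
We take $f>0$. Lines and Liouville measure refer to $g$, and $\tilde d$ is the distance of $f^2g$. Each line $\gamma_z$ joins two points $p,\,q\in\partial\Omega$ with $d(p,q)=|I_z|$, hence
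\[
\int_{I_z}f(\gamma_z(t))\,dt\geq\tilde d(p,q)=d(p,q)=|I_z|\,.
\]
The function $|I_z|$ is invariant under the flow. By Fubini's Theorem and Theorem~\ref{C}, writing $z=(x,u)$,
\[
\mu(S\Omega)\leq\int_\R\int_{\{t\in I_z\}}\frac{f(\gamma_z(t))}{|I_z|}\,d\mu\,dt=\int_\R\int_{\{-t\in I_z\}}\frac{f(x)}{|I_z|}\,d\mu\,dt=\int_{S\Omega}f(x)\,d\mu\,.
\]
Thus $\int_\Omega(f-1)\,d\vol_g\geq0$, and then
\[
\vol_{f^2g}(\Omega)-\vol_g(\Omega)\geq\int_\Omega\big(f^n-1-n(f-1)\big)\,d\vol_g\,.
\]
The last integrand is nonnegative, and vanishes only where $f=1$. Exchanging the roles of the two metrics we see that the two volumes are equal, and so $f\equiv1$.
\end{proof}

\begin{proof}[Proof (of Theorem~\ref{A})]
The metric is admissible, and all lines are defined on $\R$. The flow of Theorem~\ref{C} commutes with integer translations, so it induces a measure preserving flow on $S\T^n$, where we normalize $\mu$ to be a probability.

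We use two standard facts. First, the stable norm $\|\cdot\|$ of the periodic distance $d$ satisfies $\|k\|\leq d(0,k)$ for $k\in\Z^n$, and $d(x,y)/\|x-y\|\to1$ as $|x-y|\to\infty$, see~\cite[Section~8.5]{BBI}. Second, by John's Theorem (see~\cite[Lecture~3]{Ball}) there are $p_1,\dots,p_L\in\R^n$ and $\lambda_1,\dots,\lambda_L>0$ such that, for every $w\in\R^n$,
\begin{align}\label{john}
|p_i\cdot w|\leq\|w\|\,,&&\sum_i\lambda_i=n\,,&&\sum_i\lambda_i(p_i\cdot w)^2\geq\|w\|^2\,.
\end{align}
Define
\[
b_i(x):=\inf_{k\in\Z^n}\big\{p_i\cdot k+d(k,x)\big\}\,.
\]
This function is finite because $p_i\cdot k\geq-d(0,k)$, it is $1$-Lipschitz with respect to $d$, and $b_i(x)-p_i\cdot x$ is periodic. Let $\Phi,\,\Lambda:\R^n\to\R^L$ have components $\sqrt{\lambda_i}\,b_i(x)$ and $\sqrt{\lambda_i}\,p_i\cdot x$ respectively. Then $\Phi-\Lambda$ is periodic and bounded, $|\Lambda w|\geq\|w\|$, and $\Pi:=\Lambda(\R^n)$ is an $n$-dimensional subspace. The function $H(x,u):=D\Phi(x)u$ is defined almost everywhere on $S\T^n$. The average of $(\nabla b_i\cdot u)^2$ over $S_x$ is at most $1/n$, so by~(\ref{john})
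\begin{equation}\label{upper}
\int_{S\T^n}|H|^2\,d\mu\leq1\,.
\end{equation}
By the invariance of $\mu$ and Fubini's Theorem, for a.e.\ $z$ the map $\Phi$ is differentiable at $\gamma_z(t)$ for a.e.\ $t$. For these $z$,
\[
H_T(z):=\frac1T\int_0^TH(\phi_t(z))\,dt=\frac{\Phi(\gamma_z(T))-\Phi(\gamma_z(0))}T=\Lambda\,\frac{\gamma_z(T)-\gamma_z(0)}T+O\Big(\frac1T\Big)\,.
\]
By the mean ergodic theorem, $H_T$ converges in $L^2$ to the orthogonal projection $\overline H$ of $H$ on the invariant functions. Since $d(\gamma_z(0),\gamma_z(T))=T$, the last formula shows that $\overline H\in\Pi$ and $|\overline H|\geq1$ almost everywhere. Comparing with~(\ref{upper}), we deduce that $H=\overline H$. So $H$ is invariant, and almost everywhere it is a unit vector of $\Pi$.

It follows that, for a.e.\ $x$, the differential $D\Phi(x)$ is a linear isometry from $(\R^n,g_x)$ onto $\Pi$. After subtracting a constant, $\Phi$ takes then values in $\Pi$, and it is $1$-Lipschitz with respect to $d$, as one sees by mollification since $g$ is continuous. Moreover, the invariance of $H$ gives
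\begin{equation}\label{affine}
\Phi(\gamma_z(t))=\Phi(x)+tH(z)\qquad\hbox{for a.e.\ $z=(x,u)$ and every $t\in\R$}\,.
\end{equation}

It remains to show that $\Phi$ is a $\C^1$ diffeomorphism. Fix a unit vector $e\in\Pi$ and let $b=e\cdot\Phi$. The pairs $(x,H(z))$ for which~(\ref{affine}) holds are dense in the product of $\R^n$ and the unit sphere of $\Pi$. Passing to the limit, for every $x\in\R^n$ we find a line $\gamma$ with $\gamma(0)=x$ and $b(\gamma(t))=b(x)+t$. Since $b$ is $1$-Lipschitz,
\[
b(x)+1-d(y,\gamma(1))\leq b(y)\leq b(x)-1+d(y,\gamma(-1))\qquad\forall\,y\in\R^n\,,
\]
with equalities at $y=x$. By Lemma~\ref{dist}, $b$ is then differentiable at $x$, and $\nabla b(x)=g_x\dot\gamma(0)$ for every such line $\gamma$. If $x_j\to x$, by~(\ref{holder}) the corresponding lines subconverge in $\C^1_{\rm loc}$ to a line of the same kind through $x$. Hence $\nabla b$ is continuous.

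Therefore $\Phi:(\R^n,g)\to\Pi$ is $\C^1$, and its differential is an isometry at every point. It is proper, because $\Phi-\Lambda$ is bounded, so it is a covering of $\Pi$, and thus a diffeomorphism. Since $\Phi(x+k)=\Phi(x)+\Lambda k$ for $k\in\Z^n$, it induces the required isometry from $(\T^n,g)$ onto the flat torus $\Pi/\Lambda(\Z^n)$.
\end{proof}

\end{document}
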